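\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\fD}{\mathfrak D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{On one-point functions of the sine-Gordon model on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the sine-Gordon model on a cylinder with twists at the two ends. Jimbo, Miwa and Smirnov, and for unequal twists Boos and Smirnov, conjectured that the ratios of one-point functions of exponential fields are given by a linear integral equation built on the Destri--de Vega equation. We prove this formula, including its constant, for the continuum Hamiltonian. The proof covers every radius, all couplings $\beta^2<1/4$ ($\beta^2<2\pi$ in Coleman's normalisation), and fields of scaling dimension less than $1-2\beta^2$.
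\end{abstract}
\maketitle

\section{Introduction}

Conformal perturbation theory gives the operator product expansion of a massive model. It does not give the one-point functions, which carry all the dependence on the geometry. For the sine-Gordon model on a cylinder, Jimbo, Miwa and Smirnov \cite{JMS} proposed exact formulae for them in terms of one function $\omega$. This function solves a linear integral equation whose data come from the Destri--de Vega (DDV) equation \cite{DDV}. The formulae were obtained from the six-vertex model by a scaling limit, in which the identification of lattice operators with fields is a conjecture.

Boos and Smirnov extended the proposal to different twists at the two ends of the cylinder \cite{BS1}. In \cite{BS2} they proved several properties of $\omega$ which are necessary for it to be correct, among them an identity for the shift $\al\to\al+2p$ of the primary field. There is also strong numerical support \cite{BS1,H,HR}. None of these results proves that $\omega$ computes a matrix element of a field.

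Our goal is to prove this for the primary fields. We treat the case in which the one-point function has a meaning in Hilbert space, $\langle\Phi_a\rangle=\langle\Omega_{k'}|e^{ia\beta\varphi(0)}|\Omega_k\rangle$. Here $\Omega_k$ is the ground state with twist $k$, and $k'\equiv k+a$ modulo $1$. The result is
$$
\frac{\langle\Phi_{a+1}\rangle}{\langle\Phi_a\rangle}
=(\text{explicit gamma functions})\cdot\frac{\fD_{\al+2p}}{\fD_\al},\qquad \al=2pa,
$$
where $\fD_\al$ is the Fredholm determinant of the equation defining $\omega$. The precise statement is at the end of Section 2.

We use no lattice. We insert a field $\Psi$ with spin at the base point of the monodromy matrix and study $b(\la)=\langle\Omega_{k'}|\Psi B(\la)|\Omega_k\rangle$, where $B$ is an off-diagonal entry. The asymptotics of $b$ gives $\langle\Phi_{a+1}\rangle$ at $\la=\infty$ and $\langle\Phi_a\rangle$ at $\la=0$. On the other hand, $b$ is the source term of an inhomogeneous Baxter equation, and this relates the two asymptotics. The growth estimates needed for that follow from the unitarity of the monodromy matrix on certain rays.

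Several ingredients are taken from earlier work. The continuum transfer matrices and the use of Verma modules are due to Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ2,BLZ4}. Their conservation was formulated for perturbed defects in \cite{R,BR}. The expected analytic properties of the massive $Q$-functions are listed in \cite{LZ2}; we prove those we need. In the conformal case we use the Schr\"odinger equation of \cite{DT,BLZ5}. The boundedness of smeared vertex operators comes from \cite{Reh}.

\section{Preliminaries}

Throughout the paper
$$0<g=\beta^2<\tfrac14,\qquad \nu=1-g,\qquad p=g/\nu,\qquad q=e^{\pi ig}.$$
The circle has length $2\pi$, the radius being absorbed into the coupling $\mu$.

\subsection*{Vertex operators}
For $u,v\in\mathbb R^2$ put $d(u)=u_1-u_2$, $n(u)=u_1+u_2$ and $u\circ v=u_1v_1-u_2v_2$. For $P\in\mathbb R^2$ let $\mathcal F_P$ be the Fock space of two sets of oscillators $J_n,\bar J_n$, with $[J_m,J_n]=m\delta_{m,-n}$. On it
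$$H_0=g|P|^2+\sum_{n>0}(J_{-n}J_n+\bar J_{-n}\bar J_n),\qquad \hat n=n(P).$$
Write $\|v\|_\gamma=\|(1+H_0)^\gamma v\|$. A \emph{finite} vector is a finite sum of eigenvectors of $H_0$.

A configuration $\sigma$ of charges $u_j$ at points $x_j$, of total charge $U$, defines a form from $\mathcal F_P$ to $\mathcal F_{P+U}$:
\begin{align*}
\cV[\sigma]={}&\prod_{i<j}\bigl|2\sin\tfrac{x_i-x_j}2\bigr|^{2g\,u_i\cdot u_j}\;
e^{2ig\sum_j x_j\,(P+U/2)\circ u_j}\\
&\times{:}\exp\Bigl(-\sqrt{2g}\sum_j\sum_{n\ne0}\tfrac1n\bigl(u_{j1}J_ne^{-inx_j}+u_{j2}\bar J_ne^{inx_j}\bigr)\Bigr){:}\,.
\end{align*}
For one charge we write $V_u(x)$, and $\Phi_a=V_{(a,a)}$. Wick's theorem reads
\begin{equation}\label{wick}
\cV[\sigma]\cV[\sigma']=q^{\sum\operatorname{sgn}(x_i-x'_j)\,u_i\circ u'_j}\,\cV[\sigma\cup\sigma'].
\end{equation}

Let $2gr<1$. By Cauchy's determinant formula, the $r$-th power of the weight of $N$ positive and $N$ negative unit charges is at most $\sum_{\pi\in S_N}\prod_i|2\sin\frac12(x_i-x'_{\pi i})|^{-2gr}$. So its integral is at most $C^NN!$. This persists with a bounded excess charge, with one fixed charge $a$ such that $2gr|a|<1$, or with some charges slightly off the circle. It justifies our termwise manipulations between finite vectors.

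We need three bounds, for $0<t\le1$:
\begin{align}
&\|e^{-tH_0}V_u(x)e^{-tH_0}\|\le Ct^{-g|u|^2},\label{b1}\\
&\bigl\|\textstyle\int f(x)\Phi_{\pm1}(x)dx\;e^{-tH_0}\bigr\|\le C\|f\|_\infty t^{-2g},\label{b2}\\
&\bigl\|\textstyle\int_IV_u(x)dx\bigr\|\le C|I|^\nu,\qquad u=(\pm1,0),(0,\pm1).\label{b3}
\end{align}
The mode $n$ contributes a factor ${:}e^{zc^\dagger-\bar zc}{:}$ of norm $e^{|z|^2/2}$. Between two factors $e^{-tnc^\dagger c}$ its norm is at most $\exp(|z|^2/(e^{2tn}-1))$. Using the first bound for $n\le1/t$ and the second otherwise gives \eqref{b1}. The same estimate for $\Phi_{\mp1}(x)\Phi_{\pm1}(x')$ gives \eqref{b2}, because $\sum_{n\le N}\cos(nx)/n\ge-1$ and $4g<1$.

For \eqref{b3}, multiply $V_u$ by an independent vertex operator of dimension $g'=\frac12-g$, as in \cite{Reh}. The product is a free fermion, so smeared with $f$ it has norm $O(\|f\|_{L^2})$. Take the matrix element of the auxiliary factor between the vacuum and the normalised coherent state created by it at the centre of $I$ and Euclidean time $-|I|$. Its modulus on $I$ is of order $|I|^{-g'}$. Choosing for $f$ its inverse on $I$ gives \eqref{b3}.

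\subsection*{The ground state}
For $\mu>0$ the sine-Gordon Hamiltonian with twist $k$ is
$$H=H_0-\mu\int_0^{2\pi}(\Phi_1+\Phi_{-1})dx\qquad\text{on}\quad\mathcal H_k=\bigoplus_{j\in\mathbb Z}\mathcal F_{(k+j,k+j)}.$$
By \eqref{b2} the perturbation is bounded by $\|\cdot\|_\gamma$ for $\gamma>2g$, in particular for $\gamma=\frac12$. So $H$ is self-adjoint on $D(H_0)$, the finite vectors are a core, and the resolvent is compact and continuous in $g,k,\mu$.

Realise the oscillators so that the momentum conjugate to $\varphi$ is diagonal. Then $\Phi_a$ acts by translations, and $e^{-tH_0}$ improves positivity in each sector. Hence the Dyson series for $e^{-tH}$ improves positivity. The ground state $\Omega_k$ is therefore simple, positive and translation invariant. In particular $\langle k|\Omega_k\rangle>0$, where $|k\rangle$ is the vacuum of $\mathcal F_{(k,k)}$. The eigenvalue equation gives, for large $|j|$,
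$$\|\Omega^{(j)}\|_1\le C|j|^{-1}\bigl(\|\Omega^{(j-1)}\|_1+\|\Omega^{(j+1)}\|_1\bigr),$$
so the components of $\Omega_k$ decay faster than any exponential.

By \eqref{b1}, $\Phi_a(0)$ is a bounded form for $\|\cdot\|_\gamma$ if $\gamma>2ga^2$. For $2ga^2<1$ and $k'\equiv k+a$ we can thus define
$$\langle\Phi_a\rangle=\langle\Omega_{k'}|\Phi_a(0)|\Omega_k\rangle>0 .$$
Objects attached to $k'$ will carry a prime.

\subsection*{The integral equations}
Put
$$E_*=\mu\sin\pi g,\qquad
\ell=4\sqrt\pi\,\frac{\Gamma(p/2)}{\Gamma((1+p)/2)}\bigl(\Gamma(\nu)^2E_*\bigr)^{1/2\nu}.$$
This $\ell$ is $2\pi$ times the soliton mass of \cite{Z}. For $-p<\al<2-p$ let
$$V_\al(\theta)=\int_{\re\kappa=-1+0}
\frac{\sin\frac\pi2((1-p)\kappa+\al)}{2\sin\frac\pi2(p\kappa-\al)\cos\frac{\pi\kappa}2}\,e^{\kappa\theta}\frac{d\kappa}{2\pi i},\qquad|\im\theta|<\pi p .$$
Let $\{z\}\in(-\pi,\pi]$ denote $z$ modulo $2\pi$. The DDV equation for a real function $Z$ is
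\begin{equation}\label{ddv}
Z(\theta)=\ell\sinh\theta+2\pi k-\int_{\mathbb R}V_0(\theta-\theta')\{Z(\theta')\}\,d\theta'.
\end{equation}
Any solution is analytic for $|\im\theta|<\pi p$. We show in Section 7 that exactly one has $\im Z>0$ in the upper half of this strip.

Fix $0<\eta<\pi p/2$. For $|\im\theta|\le\eta$ define
\begin{equation}\label{logT}
\log T(\theta)=\ell\tan\tfrac{\pi p}2\cosh\theta+\sum_\pm\pm\int_{\mathbb R\pm2i\eta}
\frac{\log(1+e^{\pm iZ(\theta')})}{\sinh(\theta-\theta')}\frac{d\theta'}{2\pi i},
\end{equation}
and $\rho=T'/T$. Introduce the finite complex measure
$$\int f\,dm=\int_{\mathbb R}\Bigl(1-\frac1\rho\Bigr)f\,d\theta+\sum_\pm\int_{\mathbb R\pm i\eta}\frac{f\,d\theta}{\rho\,(1+e^{\mp iZ})},$$
and the Fredholm determinant
$$\fD_\al=\sum_{N\ge0}\frac1{N!}\int\det\bigl(V_\al(\theta_i-\theta_j)\bigr)\,dm(\theta_1)\cdots dm(\theta_N).$$
The determinants do not change under $V_\al(\theta)\to e^{c\theta}V_\al(\theta)$, and $e^\theta V_\al(\theta)$ is bounded. So the series converges.

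\begin{theorem}
Let $0<g<\frac14$, $\mu>0$, $k\in\mathbb R$ and $k'\equiv k+a$, where
\begin{equation}\label{range}
a>-\tfrac12,\qquad 2g(a+1)^2<1-2g .
\end{equation}
Put $\al=2pa$, $y=2a+1$ and
$$c(y)=\frac{\Gamma(1+gy)\,\Gamma(\frac{1+py}2)}{2\nu\sqrt\pi\;\Gamma(\nu)^{py}\,\Gamma(1+\frac{py}2)} .$$
Then
\begin{equation}\label{main}
\fD_\al\,\langle\Phi_{a+1}\rangle=E_*^{\,py}\,\frac{c(-y)}{c(y)}\;\fD_{\al+2p}\,\langle\Phi_a\rangle .
\end{equation}
Both determinants are analytic in $\ell>0$ and tend to $1$ as $\ell\to\infty$, so their zeros, if any, are isolated. For integer $a$ they have no zeros.
\end{theorem}

The case $a<-\frac12$ reduces to this one by $\varphi\to-\varphi$. Moving the contour in $V_\al$ across $\kappa=-1$ gives
\begin{equation}\label{rank}
e^{-\theta}V_{\al+2p}(\theta)=e^\theta V_\al(\theta)-\tfrac1\pi\cot\tfrac{\pi py}2 .
\end{equation}
Hence
$$\frac{\fD_{\al+2p}}{\fD_\al}=1-\frac1\pi\cot\frac{\pi py}2\int e^\theta\,\mathcal G\,dm,\qquad
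\mathcal G+V_\al*(\mathcal G\,dm)=e^{-\theta}.$$
For $\rho=1$ the integral is, up to normalisation, $\omega_{1,-1}(\al)$, and \eqref{main} is the formula of \cite{JMS}; see also \cite[(2.10)--(2.19)]{HR}. For $\rho\neq1$, the change \eqref{rank} is the rank-one perturbation behind the shift identity of \cite{BS2}.

Until the end of Section 9 we assume, unless stated otherwise, that $g$ is irrational and that both twists are \emph{admissible}:
$$|1-q^{4k+2j}|\ge\mathrm{const}\cdot(1+|j|)^{-2},\qquad j\in\mathbb Z .$$
Almost every twist is admissible.

\section{Line operators}

Call $(\pm1,0)$ chiral and $(0,\pm1)$ antichiral letters. A \emph{module} is a space graded by a height $s$, with an operator $e_u$ for each letter which shifts $s$ by $d(u)$. A configuration of letters is then a path $s(x)$ with jumps $d_j=d(u_j)$. Define
\begin{equation}\label{L}
L_{s's}=q^{-(s+s')(n+n')/2}\sum_N\sum_{u_1,\dots,u_N}\ \int\limits_{2\pi>x_1>\dots>x_N>0}(e_{u_1}\cdots e_{u_N})_{s's}\,\cV[\sigma]\,dx ,
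\end{equation}
where $n,n'$ are the initial and final values of $\hat n$.

Up to a phase, each integral is an iterated integral of the operator-valued path $x\mapsto\int_0^xV_u$. By \eqref{b3} this path is H\"older of exponent $\nu>\frac12$. Young's theory \cite{Ly} then bounds an $N$-fold ordered integral over an interval $I$ in norm by
\begin{equation}\label{young}
(C|I|^\nu)^N/(N!)^\nu .
\end{equation}
It also shows that an ordered exponential is a norm limit of products of exponentials. So the ordered exponential of an anti-Hermitian combination is unitary.

The product of two line operators is the line operator of the tensor product, with
\begin{equation}\label{cop}
e_u\mapsto e_u\otimes q^{n(u)s}+q^{-n(u)s}\otimes e_u .
\end{equation}
To see this, substitute $s(x)=\frac12(s+s')+\frac12\sum\operatorname{sgn}(x-x_j)d_j$ and use $2u\circ v=n(u)d(v)+d(u)n(v)$. The terms with $\operatorname{sgn}$ reproduce \eqref{wick}, and the others reproduce the prefactors in \eqref{L}.

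Suppose now that
\begin{equation}\label{rel}
[e_{(\epsilon,0)},e_{(0,\epsilon')}]=\delta_{\epsilon\epsilon'}\,\epsilon\mu\sin(2\pi gs),\qquad\epsilon,\epsilon'=\pm1 .
\end{equation}
We claim that $\sum_sL_{ss}$ commutes with $H$ between finite vectors of $\mathcal H_k$. For a closed path, the product of $\cV[\sigma]$ and the prefactor does not change when a jump is carried across $x=0$. The commutator with $H_0$ applies $-i\partial$ to each chiral point and $i\partial$ to each antichiral point. Integrate by parts. Only collisions of a chiral with an antichiral point contribute, and they insert $2i[e_u,e_v]V_{u+v}(x)$. By \eqref{wick}, multiplication by $\Phi_\epsilon(x)$ from the left or right inserts $q^{\pm2\epsilon s(x)}\Phi_\epsilon(x)$. These terms cancel by \eqref{rel}.

The field to be inserted at the base point is
$$\Psi=V_{(a,a+1)}(0)\,q^{-\hat n},\qquad h=g\bigl(a^2+(a+1)^2\bigr)<\nu .$$

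\begin{lemma}\label{ins}
Let $\cO$ be a norm convergent sum of products of ordered integrals, of fixed total charge. Let $\cO_\delta$ be obtained by restricting all points to $[\delta,2\pi-\delta]$. Suppose that for $\delta\le\delta_0\le1$
$$\|\cO_\delta\|\le A,\qquad\|\cO_\delta-\cO_{\delta/2}\|\le A(\delta/\delta_0)^\nu .$$
Then $|\langle u|\Psi\cO|v\rangle|\le CA\delta_0^{-h}\|u\|_1\|v\|_1$.
\end{lemma}

\begin{proof}
We use the standard edge-of-the-wedge argument for local fields. Let $u,v$ have energy at most $R$, and let $\Psi(\tau)=e^{i\tau H_0}\Psi e^{-i\tau H_0}$. The function $\langle u|\Psi(\tau)\cO_\delta|v\rangle$ is holomorphic for $\im\tau<0$, and $\langle u|\cO_\delta\Psi(\tau)|v\rangle$ for $\im\tau>0$. By \eqref{b1}, both are $O(|\im\tau|^{-h}\|\cO_\delta\|\|u\|\|v\|)$ for $|\tau|<1/R$.

By \eqref{wick}, their boundary values agree on $(-\delta,\delta)$ up to a constant phase. So they continue each other, and the mean value formula gives
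$$|\langle u|\Psi\cO_\delta|v\rangle|\le C\max(R,1/\delta)^h\|\cO_\delta\|\|u\|\|v\|.$$
Decompose general $u,v$ dyadically in energy, and apply this to each term of $\cO=\cO_{\delta_0}+\sum_j(\cO_{\delta_0/2^{j+1}}-\cO_{\delta_0/2^j})$. The sums converge since $h<\nu$.
\end{proof}

\section{Baxter equations}

Let $W(\la_1,\la_2)$ have one basis vector for each $s$ in a coset of $\mathbb Z$. A chiral jump $d=\pm1$ between the heights $r-\frac12$ and $r+\frac12$ has the weight $w_{dr}$, and an antichiral one the weight $E_*w_{dr}/(\la_1\la_2)$, where
$$w_r=\frac{\la_1q^r-\la_2q^{-r}}{q-q^{-1}} .$$
Relation \eqref{rel} holds. We write $E=\la^2$ and work on the universal cover of $E\ne0$. A function has \emph{exponent} $\kappa$ if it is $E^\kappa$ times a single-valued one.

The two-dimensional module has heights $\pm\frac12$, chiral weight $\la$ and antichiral weight $E_*/\la$. It is a subquotient of $W(q\la,q^{-1}\la)$. Denote its line operator by $M$, and put $B=M_{+-}$ and $\mathbf T=M_{++}+M_{--}$. By \eqref{wick},
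\begin{equation}\label{TPsi}
\mathbf T\Psi=\Psi\,(q^{-y}M_{++}+q^yM_{--}).
\end{equation}
Let $T(E)$ be the eigenvalue of $\mathbf T$ on $\Omega$; it will turn out to be \eqref{logT}. It is real for real $E$, since $\mathbf T(E)^\dagger=\mathbf T(\bar E)$. Parity exchanges the chiralities and gives $T(E_*^2/E)=T(E)$. Our main object is
$$b(\la)=\langle\Omega'|\Psi B(\la)|\Omega\rangle .$$

\subsection*{Factorisation}
Let $Y^\pm_U(\xi,\bar\xi)$ be the integral, over all configurations of letters with total charge $U$, of
$$\xi^{\#\text{chiral}}\;\bar\xi^{\,\#\text{antichiral}}\;q^{\pm\sum\operatorname{sgn}(x_i-x_j)d_id_j}\;\cV[\sigma].$$
The sum runs over chiral $i$ and antichiral $j$, and $\bar\xi$ is an independent variable.

Expand each weight $w_{dr}$ into its two terms. Collect the jumps carrying $\la_1^{\pm1}$ into one configuration, and those carrying $\la_2^{\pm1}$ into another. The formula for $s(x)$ and \eqref{wick} give
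\begin{equation}\label{fact}
L_{s's}=\sum_{d(U+U')=s'-s}Y^+_U(\xi_1,\bar\xi_1)\;q^{-(s+s')\hat n}\;Y^-_{U'}(\xi_2,\bar\xi_2),
\end{equation}
where $\xi_1=\la_1/(q-q^{-1})$, $\xi_2=-\la_2/(q-q^{-1})$ and $\xi_i\bar\xi_i=E_*/(4\sin^2\pi g)$. This is an operator version of the known fusion of two B\"acklund defects \cite{CZ}.

A sum $\sum_{s>r}$ will run over $s=r+\frac12,r+\frac32,\dots$. It is defined by summing the geometric progressions in \eqref{fact}. By admissibility and \eqref{young}, the result converges in each sector, with at most exponential growth in $\hat n$.

\subsection*{Fusion}
Take the tensor product \eqref{cop} of the two-dimensional module at $\la=\la_1$ with $W(\la_1,\la_2)$. The vectors $|+,t-\frac12\rangle+|-,t+\frac12\rangle$ span a submodule $W(q\la_1,\la_2)$. The classes of $|+,t-\frac12\rangle$ span the quotient $W(q^{-1}\la_1,\la_2)$. Both statements follow from
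$$q^{1/2}w_{r+1}-q^{-1/2}w_r=\la_1q^{r+1/2},\qquad q^{-1/2}w_{r+1}-q^{1/2}w_r=\la_2q^{-r-1/2}.$$
Writing $L^\pm$ for $L$ at $q^{\pm1}\la_1$, we obtain
\begin{equation}\label{fus}
\begin{aligned}
M_{++}L_{s',s}+BL_{s',s+1}&=L^+_{s'+1/2,\,s+1/2},\\
M_{--}L_{s',s}-BL_{s'-1,s}&=L^-_{s'-1/2,\,s-1/2}.
\end{aligned}
\end{equation}

\subsection*{The functions $Q_\pm$}
Define $r$ by $q^{2r}=\la_1/\la_2$. Then $w_{-r}=0$, so the heights $s>r$ form a submodule. Let $\boldsymbol\Pi=\sum_{s>r}L_{ss}$. For $\im k<0$ this is termwise a convergent trace. So $\boldsymbol\Pi$ commutes with $H$, by Section 3 and continuation in $k$.

Consequently $\mathbf T$ and $\boldsymbol\Pi$ act continuously on the vectors of $D(H_0)$ with superexponentially decaying components. Finite vectors are dense there. By Lemma \ref{ins} and \eqref{young}, the identities between forms obtained from \eqref{TPsi} and \eqref{fus} therefore extend to $\Omega,\Omega'$. (To multiply a form by one of these operators, insert $e^{-tH_0}$ and let $t\to0$.)

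The eigenvalue $\Pi(E_1,E_2)$ on $\Omega$ has exponents $-k$ and $k$. Adding the relations \eqref{fus} for $s'=s$ and summing over $s>r$, we see that it satisfies in $E_1$ the Baxter equation
\begin{equation}\label{bax}
T(E)Q(E)=Q(q^2E)+Q(q^{-2}E).
\end{equation}
Two solutions of exponent $-k$ are proportional. Indeed, their Wronskian is $q^2$-invariant of exponent $-2k$, hence zero, and then their ratio is $q^2$-invariant, hence constant. So $\Pi=Q_-(E_1)Q_+(E_2)$.

The weight of a closed path is symmetric in $\la_1,\la_2$. For $r=-\frac12$ we have $L_{00}=1$, and the rest of the sum is $\boldsymbol\Pi$ with exchanged arguments. Thus
\begin{equation}\label{wr}
Q_-(E)Q_+(q^2E)-Q_-(q^2E)Q_+(E)=1 .
\end{equation}
It follows that $Q_+$ also solves \eqref{bax}. By uniqueness, each $Q_\pm$ is real for $E>0$ up to a constant factor.

\subsection*{The equation for $b$}
Put
$$\delta\Pi=\sum_{s>r}\frac{1-q^{-2y(s-r+1/2)}}{q^y-q^{-y}}\,\langle\Omega'|\Psi L_{s+1,s}|\Omega\rangle .$$
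The denominators which arise are controlled by the admissibility of $k$ and $k'$. The coefficients $c_s$ in this sum satisfy $q^yc_s-q^{-y}c_{s-1}=1$ and $c_{r-1/2}=0$. So \eqref{TPsi} and \eqref{fus} with $s'=s+1$ give
$$T'(E_1)\,\delta\Pi(E_1,E_2)-q^{-y}\delta\Pi(q^2E_1,E_2)-q^y\delta\Pi(q^{-2}E_1,E_2)=b(\la_1)\Pi(E_1,E_2).$$
Fix $E_2$ and divide $\la_1^{-y}\delta\Pi$ by $Q_+(E_2)$. We get a holomorphic function $D$ of exponent $-k'$ with
\begin{equation}\label{inh}
T'(E)D(E)-D(q^2E)-D(q^{-2}E)=\la^{-y}b(\la)\,Q_-(E).
\end{equation}
By the uniqueness above, there is a function $D_2$ such that
\begin{equation}\label{split}
\la_1^{-y}\delta\Pi(E_1,E_2)=D(E_1)Q_+(E_2)+Q'_-(E_1)D_2(E_2).
\end{equation}

\section{The conformal case}

In this section $\mu=0$, $\Omega=|k\rangle$, $k'=k+a+1$ and $\bar k=(k+k')/2$. Collecting the phases in \eqref{L} gives
\begin{equation}\label{gas}
T^0=\int e^{-2igk\int s}\,dw,\qquad b^0=\int e^{-2ig\bar k\int s}\,dw_a .
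\end{equation}
Here $dw=\la^N\prod|2\sin\frac12(x_i-x_j)|^{2gd_id_j}dx$ is the Anderson--Yuval measure on closed paths $s(x)=\pm\frac12$. The measure $dw_a$ lives on paths from $-\frac12$ to $\frac12$ and has the extra factor $\prod(2\sin\frac12x_j)^{2gad_j}$. Let $\mathfrak z_a(\la)$ be its total mass, and let $\Lambda=\la^{1/\nu}$.

Consider the equation
$$-\partial_z^2f+\Bigl(z^{2/p}+\frac{4k^2-1/4}{z^2}\Bigr)f=\varrho Ef,\qquad\varrho=(2/g)^{2\nu}\Gamma(\nu)^2.$$
Take the solutions $\phi\sim z^{1/2+2k}$ at $0$ and $f\sim z^{-1/2p}\exp(-gz^{1/g})$ at $+\infty$. Put $f_\pm=q^{\mp1/2}f(q^{\pm1}z,q^{\mp2}E)$. Then $f_++f_-=\widetilde Tf$. If $A$ is the Wronskian of $f$ and $\phi$, then $E^kA$ solves \eqref{bax} with $\widetilde T$.

We use the following classical facts \cite{DDT,Ol}. The function $\widetilde T$ is entire in $E$, and even and entire of order one in $k$. For $|k|<\frac12$ the zeros of $A$ are positive and simple. In closed subsectors of $|\arg E|<\pi$ and of $|\arg(-E)|<\pi$ respectively,
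\begin{equation}\label{wkb}
\widetilde T=e^{m\Lambda}\bigl(1+O(\Lambda^{-1})\bigr),\qquad
A\sim\mathrm{const}\cdot(-E)^{-k}e^{c_0(-E)^{1/2\nu}},
\end{equation}
where $c_0=\pi^{-1/2}\Gamma(\frac p2)\Gamma(\frac{1-p}2)\Gamma(\nu)^{1+p}$ and $m=2c_0\sin\frac{\pi p}2$.

We claim that
\begin{equation}\label{odeim}
T^0=\widetilde T,\qquad Q^0_+\propto E^kA,\qquad
\langle0|Y^\pm_0(\xi_1,0)|0\rangle=\frac{A(E_1)}{A(0)}\Big|_{k=0},
\end{equation}
and that for $2g|a|<1$
\begin{equation}\label{za}
\mathfrak z_a(\la)\sim c(y)\,\Lambda^{-gy}e^{m\Lambda},\qquad\la\to+\infty .
\end{equation}
The statements \eqref{odeim} are due to \cite{BLZ2,BLZ5}. We include them because the same uniqueness argument gives \eqref{za}. Take first a generic $a\in(-1,-\frac12)$.

\subsection*{The operator side}
Repeat the computation of Section 4 with the sums $\sum_{s>-r}$, which begin at a bond that cannot be crossed upwards. The trace is now $\Pi(E_2,E_1)$. Use the constant coefficients $c_s=1/(q^y-q^{-y})$. Sum the first relation \eqref{fus} over $s>-r-1$ and the second over $s>-r$; the extra boundary terms vanish. Letting $\la_2\to0$, we get \eqref{inh} with $Q_-$ replaced by $Q_+=E^k(1+\cdots)$, and with $D$ equal to $E^{k-a}$ times a power series.

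By \eqref{fact}, the coefficients of these two series can have poles only at $2gk=j-gN$, with $j\in\mathbb Z$ and $N\ge1$. The residue contains $\int\cV[\sigma]\,dx\,|k\rangle$, where $\sigma$ consists of $N$ positive chiral letters. The integrand is a rotation invariant weight, times $e^{ij\sum x_i}$, times a power series in the $e^{ix_i}$. So the residue vanishes for $j\ge1$.

\subsection*{The Schr\"odinger side}
Let $f'$ be $f$ at $k'$. Put
$$\widetilde D=E^{k-a}\int_0^\infty f'\phi\,z^{-2a-2}dz,\qquad
\tilde b=\frac i2\int_{q^{1/2}\infty}^{q^{-1/2}\infty}f'_-f_+\,z^{-2a-2}dz .$$
The first integral may be taken along either of the rays $q^{\pm1/2}\mathbb R_+$. The value $\widetilde D(q^{\mp2}E)$ is the same expression with $f'_\pm$ in place of $f'$, taken along $q^{\mp1/2}\mathbb R_+$. Expand $\phi$ in $f$ and $f_+$, and note that a term containing $f$ integrates to zero between the two rays. This gives
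$$\widetilde T'\widetilde D-\widetilde D(q^2E)-\widetilde D(q^{-2}E)=E^{-a}\,\tilde b\,E^kA .$$
For the same reason $f_+$ may be replaced by $-f_-$ in $\tilde b$. So $\tilde b$ is even in $\bar k$, and like $\widetilde T$ it is entire of order one. The Frobenius expansions at $z=0$ show that $A/A(0)$ and the continuation of $\widetilde D/A(0)$ are regular at $2gk=j-gN$ for $j\ge1$.

\subsection*{Comparison}
At $E=0$ the solutions are Bessel functions. We use
$$\int_0^\infty t^{s-1}I_uK_v\,dt=\frac{2^{s-2}\,\Gamma(1-s)\prod_\pm\Gamma(\frac{s+u\pm v}2)}{\prod_\pm\Gamma(1+\frac{u\pm v-s}2)}$$
on one side, and the beta integral in \eqref{gas} on the other. They show that $T^0=\widetilde T$ to first order in $E$, and that
\begin{equation}\label{bode}
b^0=\frac{2\,\Gamma(1+gy)\Gamma(\nu)}{\pi g^2(g/2)^{2ga}}\;\la\,\tilde b
\end{equation}
to lowest order.

Suppose that the first equality holds below order $N\ge2$, and let $\Delta(k)$ be the difference at order $N$. By \eqref{bax}, $\Delta$ is $\sin\pi g(N+2k)$ times a function regular at $2gk=j-gN$, $j\ge1$. Since $\Delta$ is even, the function
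$$\Delta(k)\prod_\pm\Gamma(1-gN\pm2gk)$$
is entire of order one. We estimate it on the four diagonal rays, omitting the factor $e^{2\pi g|\im k|}$ which the gamma functions cancel.

H\"older's inequality in \eqref{gas} bounds the coefficient of $T^0$ by $|k|^{-N(1-2g)+\varepsilon}$. For the Schr\"odinger equation there are no turning points on $\mathbb R_+$. For $|E|\le1$ and $\re k>0$, the Liouville--Green approximation gives
$$A/A(0)=1+O(|k|^{2g-1}),\qquad E^{a-k}\widetilde D/A=O(|k|^{-1-2ga}).$$
So the coefficient of $\widetilde T$ is $O(|k|^{2g-1})$. The gamma functions contribute $|k|^{1-2gN}$. The product tends to zero on the rays, and $\Delta=0$ by Phragm\'en--Lindel\"of.

For \eqref{bode} at order $N\ge1$ the sine is $\sin\pi g(N+1+2k)$. The multiplier is $\prod_\pm\Gamma(1+g(a-N)\pm2g\bar k)$, of size $|k|^{1+2g(a-N)}$. The two coefficients are $O(|k|^{-(N+1)(1-2g)+\varepsilon})$ and $O(|k|^{-1-2ga})$, so again the difference vanishes. By analyticity, \eqref{bode} holds for $2g|a|<1$.

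The last equality in \eqref{odeim} follows by letting $k\to0$ in the series for $Q_+$, where only the term $U'=0$ of \eqref{fact} survives.

Finally let $E\to+\infty$. Integrate in $\tilde b$ from $q\infty$ to $q^{-1}\infty$, along a steepest path passing to the left of the turning point $z_0=(\varrho E)^{p/2}$. The Liouville--Green approximation gives
$$\tilde b\sim\pm\widetilde T\int_{z_0}^\infty\frac{z^{-2a-2}\,dz}{\sqrt{z^{2/p}-\varrho E}}
=\pm\widetilde T\,\frac p2\,(\varrho E)^{-\frac{1+py}2}\,\frac{\sqrt\pi\,\Gamma(\frac{1+py}2)}{\Gamma(1+\frac{py}2)} .$$
At $\bar k=0$ we have $b^0=\mathfrak z_a>0$, which fixes the sign and proves \eqref{za}.

\section{Growth estimates}

Put $\mathsf E(E)=\max(1,|e^{c_0(-E)^{1/2\nu}}|)$ for $|\arg(-E)|\le\pi$.

\begin{lemma}\label{gr}
Let $|\Lambda|\ge1$ and $\delta_0=|\Lambda|^{-1}$. The coefficient of $\bar\xi^j$ in $Y^\pm_U$ satisfies the hypotheses of Lemma \ref{ins} with $A=C^{j+1}|\Lambda|^{gj}\mathsf E(E)$. For $|\arg E|\le\pi\nu$, the coefficient of $(E_*/\la)^j$ in an entry of $M$ satisfies them with $A=C^{j+1}|\Lambda|^{gj}|e^{m\Lambda}|$.
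\end{lemma}

\begin{proof}
By \eqref{wick}, the $Y_U^\pm$ are, up to phases, matrix elements of the ordered exponential of
$$q^{1/2}\xi\,(\mathsf AV_{(1,0)}+\text{h.c.})+q^{-1/2}\bar\xi\,(\mathsf BV_{(0,1)}+\text{h.c.}).$$
Here $\mathsf A,\mathsf B$ are unitary translations on $\ell^2(\mathbb Z^2)$ which commute up to $q^{\pm2}$. The same holds for the anti-ordered exponential with $q$ inverted.

On the four rays where $q^{\pm1/2}\xi$ is imaginary, one of these exponentials is unitary at $\bar\xi=0$. Let $|\bar\xi|\le|\Lambda|^{-g}$ and cut the circle into about $|\Lambda|$ equal intervals. By \eqref{young}, each contributes a unitary plus $O(|\Lambda|^{-1})$. So the exponential over any interval is bounded, and for $\delta\le\delta_0$ the exponential over an interval of length $\delta$ is $1+O(|\Lambda\delta|^\nu)$. Cauchy's inequality in $\bar\xi$ gives the statement on the rays. The same argument applies to $M$ for $\arg E=\pm\pi\nu$.

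Now take a matrix element between finite vectors, and $\xi>0$. Replace the phases by $1$. The coefficient of $\bar\xi^j$ is then bounded by a constant times the partition function of a Coulomb gas with fugacity $(1+\varepsilon)\xi$ and fixed total charge. These partition functions are the Fourier coefficients in $t$ of the positive function $\mathbb E\exp(2(1+\varepsilon)\xi\int{:}\cos(X+t){:})$, where $X$ is Gaussian. So the neutral one is the largest.

By \eqref{odeim} and \eqref{wkb}, the exponential type along $\xi>0$ is thus at most that of $\mathsf E$. By \eqref{young} the matrix element has finite type in $\Lambda$. Phragm\'en--Lindel\"of now extends the bounds from the rays to the sectors, with constants independent of the vectors.

For $M$ use \eqref{fact} with $\la_{1,2}=q^{\pm1}\la$. The type along $\la>0$ is at most $2c_0\sin\frac{\pi p}2=m$, and we conclude in the same way.
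\end{proof}

In \eqref{fact} the antichiral charges are suppressed geometrically for large $E$. By \eqref{young}, so are the chiral charges larger than $C|\Lambda|$. The denominators cost at most the square of the charge. Hence for large $|E_1|=|E_2|$
\begin{equation}\label{estQ}
|\Pi|\le C|\Lambda|^3\,\mathsf E(E_1)\mathsf E(E_2),\qquad
|\delta\Pi|\le C|\Lambda|^{3+h}\,\mathsf E(E_1)\mathsf E(E_2).
\end{equation}

Let $b^{\rm ch}$ be the part of $b$ without antichiral letters. The chiral part of $\mathbf T$ has $\langle k|$ as an eigenvector, and $T=\langle k|\mathbf T|\Omega\rangle/\langle k|\Omega\rangle$. So for $|\arg E|\le\pi\nu$
\begin{equation}\label{estT}
T=e^{m\Lambda}\bigl(1+O(\Lambda^{2g-1})\bigr),\quad b=O(\Lambda^he^{m\Lambda}),\quad b-b^{\rm ch}=O(\Lambda^{h+2g-1}e^{m\Lambda}).
\end{equation}
If $|k|<\frac12$, the estimates for $\Pi$ and $T$ are uniform for bounded $\mu\ge0$. Exchanging the chiralities gives the same estimates at $E\to0$, with $\bar\Lambda=(E_*/\la)^{1/\nu}$ in place of $\Lambda$.

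\section{The DDV equation}

Put $E=E_*e^{2\nu\theta}$. Then $E\to q^2E$ becomes $\theta\to\theta+\pi ip$, and a full turn becomes $\theta\to\theta+\pi i(1+p)$. Below, $\delta$ denotes small positive constants, and $\approx$ means equality up to terms which decay faster than any exponential of $\theta$. We may assume $|k|<\frac12$.

\begin{lemma}\label{per}
Let $f$ be holomorphic in a closed right half-strip of width at least $\tau$. Suppose that $f=O(e^{K\theta})$ and $f(\theta+i\tau)-f(\theta)=O(e^{K'\theta})$, where $-2\pi/\tau<K'<K<2\pi/\tau$ and $K'\ne0$. Then $f=\mathrm{const}+O(e^{K'\theta})$ in interior half-strips.
\end{lemma}

\begin{proof}
Apply Cauchy's formula with the periodic kernel $(e^{2\pi(\theta'-\theta)/\tau}-1)^{-1}$ to a half-strip of width $\tau$. The two horizontal sides combine into an integral of the increment.
\end{proof}

\subsection*{Asymptotics of $Q_\pm$}
In the strip $0<\im\theta<\pi(1+p)$ put $\widehat Q_\pm=Q_\pm e^{-c_0(-E)^{1/2\nu}}$. For $|v|\le\pi p$ let $f_v(\theta)=\widehat Q_-(\theta+iv)\widehat Q_+(\theta)$.

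For $0<\im\theta\le\frac\pi2$ we have $\mathsf E(\theta-\pi ip)/\mathsf E(\theta+\pi ip)\approx0$. For $-\frac\pi2\le\im\theta<0$ the inverse ratio is $\approx0$. So one term of \eqref{bax} is negligible, and \eqref{estQ}, \eqref{estT} give
$$f_v=O(e^{3\theta}),\qquad f_v(\theta+\pi ip)\approx f_v(\theta)\bigl(1+O(e^{-\delta\theta})\bigr).$$
Since $3<2/p$, repeated use of Lemma \ref{per} gives $f_v=C_v+O(e^{-\delta\theta})$. For $\arg E=-\pi g$ both terms of \eqref{wr} have modulus $|f_0|$. Hence $|C_0|\ge\frac12$.

The limit $C_v/C_0$ of $\widehat Q_-(\theta+iv)/\widehat Q_-(\theta)$ is multiplicative in $v$ and equals $1$ at $v=\pi p$. So it is $e^{2ijv/p}$ for an integer $j$. The convergence is uniform in $\mu$ when written in terms of $\Lambda$, and $j=0$ at $\mu=0$ by \eqref{wkb}. Thus $j=0$.

A bound on all small vertical increments of a holomorphic function gives the same bound on its derivative. Indeed, it controls the mean of the derivative over a vertical segment and, by Cauchy's inequality, its oscillation. We conclude that $\widehat Q_\pm$ tend exponentially fast to nonzero constants inside the strip. By parity the analogous statement holds at $\theta\to-\infty$.

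\subsection*{Zeros}
For $Q=Q_\pm$ let $\mathfrak a=Q(q^{-2}E)/Q(q^2E)$. It has modulus $1$ for $E>0$. The large zeros of $Q$ lie in a thin sector around $E>0$ and satisfy $\mathfrak a=-1$. In this sector $\partial_\theta\log\mathfrak a\sim i\,\mathrm{const}\cdot\Lambda$. So the large zeros are positive, uniformly for bounded $\mu$.

Let $S$ be the set of $\mu>0$ for which all zeros of $Q_+Q_-$ are positive and $T$ has no positive zeros. For $\mu\in S$, the Hadamard products over the zeros show that $|\mathfrak a|<1$ for $\im E>0$, and that the phase of $\mathfrak a$ has positive derivative for $E>0$. So by \eqref{bax} the zeros of $T$ are negative and those of $Q_\pm$ are simple. By \eqref{wr}, $Q_+$ and $Q_-$ have no common zeros.

Simple real zeros stay real, so $S$ is open. It is closed by Hurwitz's theorem. As $\mu\to0$, the functions $Q_+Q_-$ and $T$ converge to their conformal values uniformly on $E_*\le|E|\le R$, and $T^0>0$ for $E\ge0$ by \eqref{gas}. With Section 5 and parity, this shows that $S$ contains all small $\mu$. Hence $S=(0,\infty)$.

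\subsection*{The equation}
We can now take logarithms:
$$u=\log Q_--\frac{\ell\cosh(\theta-\frac{\pi i}2(1+p))}{2\cos\frac{\pi p}2},\qquad t=\log T-\ell\tan\tfrac{\pi p}2\cosh\theta .$$
Both $\partial_\theta u$ and $t$ decay exponentially. Define
$$iZ=i\ell\sinh\theta+2\pi ik+u(\theta+\pi i)-u(\theta+\pi ip),$$
so that $e^{iZ}=\mathfrak a$ for $Q=Q_-$. Above and below the real axis, \eqref{bax} reads
\begin{align*}
\log(1+e^{iZ})&=t(\theta)+u(\theta)-u(\theta+\pi ip),\\
\log(1+e^{-iZ})&=t(\theta)+u(\theta+\pi i+\pi ip)-u(\theta+\pi i).
\end{align*}
The difference of the left-hand sides on the real axis is $i\{Z\}$. Solving for $\partial_\theta u$ and $t$ by Fourier transform gives \eqref{ddv} and \eqref{logT}.

\subsection*{Uniqueness and dependence on parameters}
Let $K$ be the convolution which multiplies $e^{\kappa\theta}$ by $\sin\frac\pi2(1-p)\kappa/\sin\frac\pi2(1+p)\kappa$. Its kernel is positive and $O(e^{-2\nu|\theta|})$. It fixes $\sinh\theta$, and $(1-K)V_0=K$. So \eqref{ddv} implies
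\begin{equation}\label{count}
Z=4\pi gk+2\pi K*N,\qquad 2\pi N=Z-\{Z\}.
\end{equation}
Our solutions are increasing. Let $Z(\theta_j)=(2j+1)\pi$, and let $\tilde\theta_j$ belong to a second solution $\tilde Z$. Then $\tilde\theta_j-\theta_j\to0$ as $j\to\pm\infty$. Suppose this difference has a positive maximum $\varepsilon$. Then \eqref{count} gives $\tilde Z(\theta+\varepsilon)>Z(\theta)$, which fails at the maximising $\theta_j$. By symmetry, the solution is unique.

By \eqref{ddv}, $Z-\ell\sinh\theta$ is bounded in closed substrips, uniformly in $\ell$ and locally uniformly in $g,k$. Montel's theorem and uniqueness give existence and continuity for all $g,k$. The same bound shows that $dm\to0$ in total variation as $\ell\to\infty$, so $\fD_\al\to1$.

Next let $\rho=1$, and let $f+V_0*(f\,dm)=0$ with $f$ bounded. Taking residues and applying $1-K$ gives
$$f(\theta)=2\pi\sum_jK(\theta-\theta_j)\frac{f(\theta_j)}{\partial_\theta Z(\theta_j)},\qquad
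\partial_\theta Z=2\pi\sum_jK(\theta-\theta_j).$$
So the sequence $f(\theta_j)/\partial_\theta Z(\theta_j)$ tends to zero and is a strictly positive average of itself. It therefore vanishes, and $\fD_0\ne0$.

This operator is the linearisation of \eqref{ddv} written on the lines $\mathbb R\pm i\eta$. By the implicit function theorem, $Z$ and hence all $\fD_\al$ are analytic in $\ell$.

\section{Asymptotics of $b$}

In this section we show that for positive $\la$
\begin{equation}\label{lim}
\lim_{\la\to\infty}\Lambda^{gy}\,\frac bT=c(y)\langle\Phi_{a+1}\rangle,\qquad
\lim_{\la\to0}\bar\Lambda^{-gy}\,\frac bT=c(-y)\langle\Phi_a\rangle .
\end{equation}
Since $h+gy=2g(a+1)^2$, the bounds \eqref{range} and \eqref{estT} allow us to replace $b$ by $b^{\rm ch}$ in the first limit.

Put $s_n=\int s(x)e^{-inx}dx$ and $\mathbf a(s)=-i\sqrt{2g}\sum_{n>0}s_nJ_n$. We have $\sum d_je^{-inx_j}=1+ins_n$ and $\sum d_jx_j=\pi-s_0$. So the chiral part of $\Psi B$ is
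\begin{equation}\label{avg}
\int dw_a(s)\;e^{-\mathbf a(s)^\dagger}\,\Phi_{a+1}(0)\,e^{\mathbf a(s)}\,e^{-ig(\hat n+a+1)s_0};
\end{equation}
all constant phases cancel. We prove that $s\to0$ weakly in probability, and that the matrix element of the integrand is bounded and weakly continuous in $s$.

\subsection*{The paths}
Consider first the normalised measure $dw$. By \eqref{gas}, \eqref{wkb} and \eqref{odeim}, the characteristic function of $s_0$ tends to $1$. So $\mathbb E s_0^2\to0$.

This measure is reflection positive. Fix $s(0)$ and $s(\pi)$, and put $t_j=\tan\frac12|x_j|$ for $x_j\in(-\pi,\pi)$. Up to factors depending on one half-circle only, the interaction between the two halves is
$$\exp\Bigl(2g\int_0^\infty\varphi(r)\varphi'(r)\frac{dr}r\Bigr),\qquad\varphi(r)=\sum_jd_j(e^{-rt_j}-e^{-r}),$$
where $\varphi'$ belongs to the reflected lower half. This kernel is positive definite. Hence $\mathbb E\,s(x)s(-x)\ge0$, and by rotation invariance all pair correlations are nonnegative. Therefore $\mathbb E|s_n|^2\le\mathbb Es_0^2\to0$.

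The measure $dw_{-1}$ describes closed paths with a marked downward jump at $0$. So the event $X=\{|s_n|>\varepsilon\}$ has probability $\mathbb P_{-1}(X)=\mathbb E(N1_X)/\mathbb EN$, where $N$ is the number of jumps. By \eqref{wkb}, $\mathbb EN^2\sim(\mathbb EN)^2$, so $\mathbb P_{-1}(X)\to0$.

For general $a$, write $a=-\vartheta+(1-\vartheta)a'$ with $0<\vartheta<1$ and $2g|a'|<1$. H\"older's inequality gives
$$\mathfrak z_a\,\mathbb P_a(X)\le\mathfrak z_{-1}^\vartheta\,\mathfrak z_{a'}^{1-\vartheta}\,\mathbb P_{-1}(X)^\vartheta .$$
The power of $\Lambda$ in \eqref{za} is linear in $a$. So $\mathbb P_a(X)\to0$.

\subsection*{The integrand}
Choose $\gamma$ with $\max(2g,2g(a+1)^2)<\gamma<1-2g$, and let $|s|\le\frac12$. Commuting $e^{\mathbf a(s)}$ with $\Phi_{\pm1}(x)$ at Euclidean time $-\tau$ multiplies the latter by
$$\exp\Bigl(\mp2g\int s(x')\,d_{x'}\log\bigl(1-e^{-\tau+i(x-x')}\bigr)\Bigr).$$
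This factor has modulus at most $(\coth\frac\tau2)^{2g}$ and is $1+O(e^{-\tau})$ for large $\tau$. By \eqref{b2}, the resulting change $\Delta H(\tau)$ of the Hamiltonian satisfies
$$\|\Delta H(\tau)v\|\le C\tau^{-2g}e^{-\tau/2}\|v\|_\gamma .$$

Let $\widehat H$ be $H$ minus its lowest eigenvalue. Then $\|e^{-\tau\widehat H}v\|_\gamma\le C(1+\tau^{-\gamma})\|v\|$. Since $\gamma+2g<1$, the Volterra series
$$\Omega(s)=\sum_N(-1)^N\!\!\int\limits_{0<\tau_1<\dots<\tau_N}\!\!e^{-\tau_1\widehat H}\Delta H(\tau_1)e^{-(\tau_2-\tau_1)\widehat H}\cdots\Delta H(\tau_N)\,\Omega\;d\tau$$
converges in $\|\cdot\|_\gamma$, uniformly in $s$. By dominated convergence it is continuous in this norm under weak convergence of $s$.

Let $s^{(t)}$ be the Poisson smoothing of $s$. Then
$$e^{\mathbf a(s)}e^{-tH_0}\Omega=e^{-tH_0}\Omega(s^{(t)}).$$
Indeed, $\Omega$ is proportional to $\lim_{\tau\to\infty}e^{-\tau\widehat H}|k\rangle$, and $e^{\mathbf a(s)}e^{-tH_0}$ is bounded. Move $e^{\mathbf a(s)}$ through the Dyson series of $e^{-\tau H}$ until it acts trivially on $|k\rangle$, and re-expand around $H$.

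Now evaluate \eqref{avg} between $e^{-tH_0}\Omega'$ and $e^{-tH_0}\Omega$, and let $t\to0$:
$$b^{\rm ch}=\int dw_a(s)\,\langle\Omega'(-s)|\Phi_{a+1}(0)\,e^{-ig(\hat n+a+1)s_0}|\Omega(s)\rangle .$$
The integrand is bounded and weakly continuous. So $b^{\rm ch}/\mathfrak z_a\to\langle\Phi_{a+1}\rangle$, and \eqref{za} gives the first limit in \eqref{lim}.

As $\la\to0$ only the antichiral letters survive. Their total charge is $(0,-1)$, which turns $\Psi$ into $\Phi_a$. Their measure is $dw_{-1-a}$ with fugacity $E_*/\la$, and the constant phases cancel again. This gives the second limit.

\section{Shift of $\al$}

It remains to relate the two limits \eqref{lim} by means of \eqref{inh}. Write $Q=Q_-$, $Q'=Q'_-$ and
$$F=\la^{-y}b/T,\qquad f=e^{y\theta}F,\qquad\chi=D/Q',\qquad\psi=D/Q .$$
The function $\chi$ is single-valued in $E$, and $\psi$ has exponent $-a$. By \eqref{lim},
\begin{equation}\label{ratio}
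\frac{f(+\infty)}{f(-\infty)}=\frac{c(y)\,\langle\Phi_{a+1}\rangle}{E_*^{\,py}\,c(-y)\,\langle\Phi_a\rangle}.
\end{equation}

\subsection*{Asymptotics of $\psi$}
Take $E_2=-|E_1|$ in \eqref{split}. By \eqref{estQ} and Section 7, the vertical increments of $\chi$ are $O(e^{K|\theta|})$ in the region where $\mathsf E>1$, with $K=\nu y+h+3$. As in Section 7, the same bound follows for $\partial_\theta\chi$, and then for $\chi$. Using \eqref{split} again, $D/\mathsf E$ grows at most exponentially in $\theta$ everywhere. From \eqref{range} and $g<\frac14$ we get
$$0<py<1,\qquad K<\sqrt{2/g}+3<2/p .$$

Let $R=Q/Q'$. Dropping the negligible terms in \eqref{inh}, we find
\begin{equation}\label{chi}
\chi(\theta)-\chi(\theta\pm\pi ip)\approx F(\theta)R(\theta\pm\pi ip),\qquad0<\pm\im\theta\le\tfrac\pi2 .
\end{equation}
Take $\im\theta=\frac\pi2$, and compare the upper relation at $\theta$ with the lower one at $\theta-\pi i$. Their left-hand sides are opposite. Since $R$ has exponent $a$, this gives
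$$f(\theta)\approx\rho(\theta)f(\theta-\pi i).$$
By \eqref{estT}, $f=O(e^{2g(a+1)^2|\theta|})$ and $\rho-1=O(e^{-(1-2g)|\theta|})$. By \eqref{range} the product of these bounds decays. So Lemma \ref{per} with $\tau=\pi$ shows that $f$ tends to $f(\pm\infty)$ exponentially fast in $|\im\theta|<\frac\pi2$.

Now apply Lemma \ref{per} with $\tau=\pi p$ to \eqref{chi}, after subtracting the obvious particular solution. In the strip $0<\im\theta<\pi(1+p)$ we obtain
$$\chi=\chi_\pm+\frac{f(\pm\infty)R(\pm\infty)}{1-e^{-\pi ipy}}\,e^{-y\theta}\bigl(1+O(e^{-\delta|\theta|})\bigr),\qquad\theta\to\pm\infty .$$
We may add a multiple of $Q'$ to $D$, so we can assume $\chi_+=0$. The constant $\chi_-$ is subleading because $y>0$. Therefore $e^{y\theta}\psi$ tends exponentially fast to $f(\pm\infty)/(1-e^{-\pi ipy})$.

\subsection*{The integral equation}
Put
$$G(\theta)=\psi(\theta-\pi ip)-\psi(\theta+\pi ip)=e^{2\pi ia}\psi(\theta+\pi i)-\psi(\theta+\pi ip).$$
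It is holomorphic for $|\im\theta|<\pi p$. The function $\mathsf G=e^{y\theta}G$ has the limits
$$\mathsf G(\pm\infty)=i\cot\tfrac{\pi py}2\,f(\pm\infty).$$

Divide \eqref{inh} by $T'Q$. With $\psi_{\rm reg}=(F+\psi(\theta+\pi ip))/\rho$, which is holomorphic near the real axis, the result can be written in two ways:
\begin{align*}
\psi&=\psi_{\rm reg}+\frac{G}{\rho\,(1+e^{-iZ})}&&\text{on }\mathbb R+i\eta,\\
\psi-G&=\psi_{\rm reg}-\Bigl(1-\frac1\rho\Bigr)G-\frac{G}{\rho\,(1+e^{iZ})}&&\text{on }\mathbb R-i\eta .
\end{align*}
Multiply by $e^{y\theta}$, differentiate, take the Fourier transforms along the two lines, and subtract. The term $\psi_{\rm reg}$ drops out, and the right-hand sides combine into $G\,dm$.

Consider a mode $\psi=e^{\kappa\theta}$ in the strip $0<\im\theta<\pi(1+p)$. The difference of the left-hand sides multiplies it by $(1-e^{\pi ip\kappa})(1+e^{\pi i(\kappa+2a)})$. The passage from $\psi$ to $G$ multiplies it by $e^{\pi i(\kappa+2a)}-e^{\pi ip\kappa}$. The ratio of the second factor to the first is minus the symbol of $V_\al$ at $\kappa+2a$. Since $e^\theta V_\al(\theta)\to0$ at $-\infty$, integrating back gives
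$$\mathsf G+(e^\theta V_\al)*(\mathsf G\,dm)=\mathsf G(-\infty).$$
Letting $\theta\to+\infty$ here, we find
$$\mathsf G(+\infty)=\mathsf G(-\infty)-\frac1\pi\cot\frac{\pi py}2\int\mathsf G\,dm .$$

By \eqref{rank}, the operators defining $\fD_{\al+2p}$ and $\fD_\al$ differ by exactly this rank-one term. Cramer's rule, written with the Fredholm minor so that invertibility is not needed, gives
$$\mathsf G(-\infty)\,\fD_{\al+2p}=\mathsf G(+\infty)\,\fD_\al .$$
Together with \eqref{ratio}, this is \eqref{main}.

Both sides of \eqref{main} are continuous in $g,k,a$, by Sections 2 and 7. So the assumptions of irrationality and admissibility can be dropped. For integer $a$ we have $\rho=1$ and $\fD_0\ne0$. Since the one-point functions are positive, \eqref{main} shows by induction that none of the determinants vanishes. The theorem is proved.

\section{Conclusion}

We have shown that the linear integral equation of \cite{JMS,BS1,BS2} computes matrix elements of exponential fields in the continuum sine-Gordon model, at every radius and for equal or different twists. For equal twists and $2gN^2<1-2g$, iterating \eqref{main} from $\langle\Phi_0\rangle=1$ gives the one-point functions themselves:
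$$\langle e^{iN\beta\varphi}\rangle=E_*^{\,pN^2}\;\frac{\fD_{2pN}}{\fD_0}\;\prod_{j=1}^N\frac{c(1-2j)}{c(2j-1)} .$$
For $k=0$ these are the one-point functions at finite temperature. As $\ell\to\infty$ the determinants tend to $1$, in agreement with the formula of \cite{LZ1}.

Three things are not covered. First, the restrictions $g<\frac14$ and \eqref{range} come from our estimates, and the formula is expected to hold beyond them. Second, we have not treated the descendant fields. Third, in the perturbed generalised minimal model of \cite{BS2} the two twists and $\al$ are independent. Our theorem proves the formula on the planes $k'-k-a\in\mathbb Z$, where that model reduces to the sine-Gordon one. Away from these planes it remains a conjecture.

\end{document}
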